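# The cohomology groups of Drinfeld modular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine each $\ell$-adic cohomology group of the Drinfeld modular varieties, in every rank and level and over every global function field, as a representation of $GL_r(\mathbb A_f)\times\mathrm{Gal}(\bar F/F)$. The Galois action is semisimple, nothing cancels in the alternating sum, and below the middle degree the ordinary cohomology is of Artin–Tate type. We also compute the homology of the congruence subgroups of $GL_r(F)$ with coefficients in any generalised Steinberg representation.

## Introduction

**0.1.** — Let $F$ be a global field of characteristic $p$, let $\infty$ be a place of $F$, and let $A$ be the ring of functions regular away from $\infty$. Write $\mathbb A=F_\infty\times\mathbb A_f$ for the adeles. Fix $r\ge2$, a prime $\ell\neq p$ and an isomorphism $\bar{\mathbb Q}_\ell\simeq\mathbb C$.

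Drinfeld $A$-modules of rank $r$ with a small level $K\subset GL_r(\mathbb A_f)$ are classified by a smooth affine $F$-variety $M_K$ of dimension $r-1$. The spaces
$$H^i_c=\varinjlim_K H^i_c(M_K\otimes_F\bar F,\bar{\mathbb Q}_\ell)$$
are representations of $GL_r(\mathbb A_f)\times\mathrm{Gal}(\bar F/F)$.

The case $r=2$ is due to Drinfeld [Dr]. For general $r$, Laumon's two volumes [La] describe the alternating sum $\sum(-1)^iH^i_c$ by means of the trace formula. As $M_K$ is not proper, its cohomology is not pure, so weights do not separate the degrees. Schneider and Stuhler [SS] computed the individual groups for *compact* quotients of Drinfeld's symmetric space. For $M_K$ with $r\geq3$ they have not, to our knowledge, been determined. We determine them here.

**0.2.** — A *Steinberg datum* is a sequence $\pi=(\pi_1,\dots,\pi_t)$, where $\pi_j$ is a cuspidal automorphic representation of $GL_{n_j}(\mathbb A)$, $\sum n_j=r$, and each $\pi_{j,\infty}$ is the Steinberg representation (the trivial character if $n_j=1$). Let $I(\pi)$ be the representation of $GL_r(\mathbb A_f)$ obtained from $\pi$ by unnormalised parabolic induction.

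If two neighbours $\pi_j,\pi_{j+1}$ are the same character $\chi$, then replacing them by the character $\chi\circ\det$ of $GL_2$ gives a subrepresentation of $I(\pi)$. Let $\Pi_0(\pi)$ be the quotient of $I(\pi)$ by all these subrepresentations. If $\pi$ begins with $k+1$ equal characters, let $\Pi_k(\pi)$ be the analogous quotient of the subrepresentation in which these $k+1$ characters are merged; see 4.1. Finally, let $\sigma(\pi_1)$ be the Galois representation of dimension $n_1$ and weight $n_1-1$ attached to $\pi_1$ in 3.1.

**Theorem 1.** *The space $H^i_c$ vanishes for $i<r-1$, and*
$$H^{r-1}_c\simeq\bigoplus_\pi\Pi_0(\pi)\otimes\sigma(\pi_1),$$
*where $\pi$ runs over all Steinberg data. For $k\geq1$,*
$$H^{r-1+k}_c\simeq\bigoplus_\pi\Pi_k(\pi)\otimes\sigma(\pi_1)(-k),$$
*where $\pi$ runs over the Steinberg data that begin with $k+1$ equal characters.*

These are isomorphisms of representations, with no semisimplification. Poincaré duality gives the cohomology without supports.

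**0.3.** — The main step is the computation, in Theorem 4.2, of the homology of congruence subgroups with coefficients in the $2^{r-1}$ generalised Steinberg representations of $GL_r(F_\infty)$. For the trivial representation this is a theorem of Harder [H2]. For the Steinberg representation, the group in degree zero is dual to the space of automorphic forms studied by Kondo and Yasuda [KY].

We complete the space of compactly supported automorphic functions with respect to the Bernstein centre at $\infty$, at the point given by the trivial representation. The part belonging to a datum $\pi$ becomes a lattice defined by conditions on residues. We split this lattice into modules of rank one, whose Ext groups are easy to compute. Uniformisation at $\infty$ then gives the Hecke modules $H^i_c$, and the congruence relation identifies the Galois action.

**0.4.** — The description by residues is a function field counterpart of Franke's filtration [F1]. Generalised Steinberg modules over the finite adeles also appear in his study [F2] of the summand of Eisenstein cohomology attached to the constant function. Lemma 7.1 is an elementary case of the finiteness over Hecke algebras studied by Xue [X]. We treat constant coefficients $\bar{\mathbb Q}_\ell$ only, and say nothing about torsion.

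**0.5.** — Part I collects the local, geometric and automorphic material. Part II states the theorems, Part III proves them, and Part IV gives some consequences.

# Part I. Notation and recollections

We put $G=GL_r$, $G_\infty=G(F_\infty)$, $G_f=G(\mathbb A_f)$ and $\Delta=\{1,\dots,r-1\}$. For $\varepsilon\subset\Delta$, let $P_\varepsilon$ be the upper triangular parabolic subgroup whose Levi factor has simple roots $\varepsilon$. We write $[k]=\{1,\dots,k\}$, with $[0]=\emptyset$.

For a place $v$, let $q_v$ be the order of the residue field and $\Phi_v$ a geometric Frobenius element. Levels $K$ are contained in a proper principal congruence subgroup of $G(\hat A)$.

## 1. Representations of $G_\infty$

### 1.1. Generalised Steinberg representations

For a ring $\Lambda$, put
$$v_\varepsilon(\Lambda)=C^\infty(P_\varepsilon\backslash G_\infty,\Lambda)\Big/\sum_{\varepsilon'\supsetneq\varepsilon}C^\infty(P_{\varepsilon'}\backslash G_\infty,\Lambda).$$
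This module is free over $\Lambda$ and finitely generated over $\Lambda[G_\infty]$ [SS, §4]. We write $v_\varepsilon=v_\varepsilon(\mathbb C)$.

Let $a_i=i-\frac{r+1}2$ for $1\le i\le r$. For an ordering $w$ of $a_1,\dots,a_r$, let $\varepsilon(w)$ be the set of $i\in\Delta$ such that $a_i$ comes before $a_{i+1}$. The following facts hold over any non-archimedean local field [Z, §2].

- The representation $C^\infty(P_\emptyset\backslash G_\infty)$ is multiplicity free, with constituents the $v_\varepsilon$. Its only irreducible quotient is the Steinberg representation $v_\emptyset$.
- The exponents of the normalised Jacquet module of $v_\varepsilon$ are the orderings $w$ with $\varepsilon(w)=\varepsilon$.
- The contragredient of $v_\varepsilon$ is $v_{\varepsilon^*}$, where $\varepsilon^*=\{r-i:i\in\varepsilon\}$.

### 1.2. The completed Iwahori–Hecke algebra

Let $\mathrm{Iw}\subset G_\infty$ be the standard Iwahori subgroup, $\mathcal H$ its Hecke algebra and $Z$ the centre of $\mathcal H$. Taking Iwahori invariants identifies the Bernstein block of the $v_\varepsilon$ with the category of $\mathcal H$-modules.

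Let $\mathfrak m\subset Z$ be the annihilator of the trivial representation. The $a_i$ are distinct, so the completion of $Z$ at $\mathfrak m$ is $R=\mathbb C[[y_1,\dots,y_r]]$, where $y_i$ deforms the exponent $a_i$. Put
$$x_i=y_{i+1}-y_i,\qquad x_S=\prod_{i\in S}x_i\quad(S\subset\Delta).$$

Let $\mathcal A$ be the algebra of matrices over $R$, with rows and columns indexed by the subsets of $\Delta$, whose $(\varepsilon,\varepsilon')$ entry is divisible by $x_{\varepsilon'\smallsetminus\varepsilon}$. Its diagonal idempotents are denoted $e_\varepsilon$.

**Lemma 1.2.1.** *The algebra $\mathcal H\otimes_ZR$ is Morita equivalent to $\mathcal A$. Under this equivalence $e_\varepsilon$ cuts out the generalised weight space of any ordering $w$ with $\varepsilon(w)=\varepsilon$, and $v_\varepsilon$ becomes the one-dimensional module on which $e_\varepsilon$ acts by $1$.*

*Proof.* We use the Bernstein presentation and its intertwining elements [Lu, §§3, 5]. The completed commutative subalgebra is $\bigoplus_wRe_w$. As the central character is regular, $e_w(\mathcal H\otimes R)e_{w'}$ is free of rank one over $R$. It is generated by the product $g_{w,w'}$ of the intertwining elements along a shortest path from $w'$ to $w$.

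These elements satisfy the braid relations. The square of one of them is a unit, unless it exchanges $a_i$ and $a_{i+1}$, in which case it is a unit times $x_i$. Let $w_0$ be the decreasing ordering. Then, up to a unit,
$$g_{w,w'}\,g_{w',w_0}=x_{\varepsilon(w')\smallsetminus\varepsilon(w)}\,g_{w,w_0}.$$
So the action on the basis $(g_{w,w_0})_w$ identifies $\mathcal H\otimes R$ with the algebra of matrices whose $(w,w')$ entry is divisible by $x_{\varepsilon(w')\smallsetminus\varepsilon(w)}$. Idempotents with the same $\varepsilon(w)$ are conjugate, and we keep one of each kind. ∎

Let $\delta\subset\Delta$, and put $R_\delta=R/(x_i:i\in\delta)$. For $S\subset\Delta\smallsetminus\delta$, let $L_S$ be the quotient of the column module $x_S^{-1}\mathcal Ae_S$ given by
$$e_\varepsilon L_S=\begin{cases}x_{S\cap\varepsilon}^{-1}R_\delta&\text{if }\varepsilon\cap\delta=\emptyset,\\0&\text{otherwise.}\end{cases}$$
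Its largest semisimple quotient is $v_S$.

**Lemma 1.2.2.** *Let $L$ be a finite direct sum of modules $L_S$. Then $\mathrm{Ext}^h_{\mathcal A}(L,v_\varepsilon)$ vanishes unless $h=|\varepsilon\cap\delta|$. For this $h$ it is isomorphic to $\mathrm{Hom}_{\mathcal A}(L,v_{\varepsilon\smallsetminus\delta})$, functorially in $L$.*

*Proof.* The algebra $\mathcal A$ is the completed tensor product of $\mathbb C[[y_1]]$ and the hereditary orders
$$\mathcal A_i=\begin{pmatrix}\mathbb C[[x_i]]&x_i\mathbb C[[x_i]]\\ \mathbb C[[x_i]]&\mathbb C[[x_i]]\end{pmatrix},\qquad i\in\Delta.$$
Write $\mathcal A=\mathcal A'\hat\otimes\mathcal A''$, where $\mathcal A''$ collects the factors with $i\in\delta$. Then $L$ is projective over $\mathcal A'$. For $i\in\delta$, the factor $\mathcal A_i$ acts on $L$ through its simple module $u_i$ indexed by $\emptyset$.

The module $u_i$ is the cokernel of the inclusion of the second column of $\mathcal A_i$ in the first. Hence $\mathrm{Ext}^*(u_i,u_i)$ is a line in degree $0$, and $\mathrm{Ext}^*$ from $u_i$ to the other simple module is a line in degree $1$. The Künneth formula gives the result. ∎

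Let $\mathrm{St}_\delta$ be the Steinberg representation of the Levi factor of $P_\delta$. Twist it by the universal unramified character with values in $R_\delta$, apply unnormalised induction, and call $\hat I_\infty$ the resulting $\mathcal A$-module.

Suppose that $i\notin\delta$ separates two blocks of size one. Merging them into a character of $GL_2$ defines a submodule $\hat I_\infty^{(i)}\subset\hat I_\infty/x_i$.

**Lemma 1.2.3.** *We have $\hat I_\infty\simeq L_\emptyset$. The submodule $\hat I^{(i)}_\infty$ is the sum of the components $e_\varepsilon(\hat I_\infty/x_i)$ with $i\in\varepsilon$.*

*Proof.* By the geometric lemma, $e_\varepsilon\hat I_\infty$ is free of rank one over $R_\delta$ if $\varepsilon\cap\delta=\emptyset$, and is zero otherwise. The special fibre of $\hat I_\infty$ is a quotient of $C^\infty(P_\emptyset\backslash G_\infty)$, so its only irreducible quotient is $v_\emptyset$. By Nakayama's lemma $\hat I_\infty$ is a quotient of $\mathcal Ae_\emptyset$, and its components show that it is $L_\emptyset$.

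The submodule $\hat I^{(i)}_\infty$ is a direct summand over $R_\delta/x_i$. By the geometric lemma its exponents are the $w$ with $\varepsilon(w)\cap\delta=\emptyset$ and $i\in\varepsilon(w)$. ∎

## 2. Geometric recollections

### 2.1. Uniformisation

A level structure on a Drinfeld module is a $K$-orbit of isomorphisms $\eta$ from the column vectors $\mathbb A_f^r$ to its adelic Tate module. An element $g\in G_f$ acts on the tower by $\eta\mapsto\eta g$.

Let $\Omega$ be the complement of the $F_\infty$-rational hyperplanes in the projective space of row vectors, viewed as a Berkovich space. An element $\gamma\in G_\infty$ acts on it by $\omega\mapsto\omega\gamma^{-1}$. By [Dr],
$$(M_K\otimes F_\infty)^{\rm an}=G(F)\backslash(\Omega\times G_f/K),\tag{2.1.1}$$
and the quotient map is an étale $G(F)$-torsor.

Let $\Lambda=\mathbb Z/\ell^n$. The geometric cohomology of $\Omega$ with compact support is
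$$H^{r-1+k}_c(\Omega,\Lambda)\simeq v_{[k]^*}(\Lambda)(-k),\qquad0\le k\le r-1,\tag{2.1.2}$$
and it vanishes in the other degrees [SS], [Da, §3]. The parabolic $P_{[k]^*}$ is the stabiliser of a flag of subspaces of $F_\infty^r$ of dimensions $1,\dots,r-1-k$.

### 2.2. The congruence relation

Let $v$ be a place at which $K$ is maximal, with uniformiser $\varpi$. Let $T_{v,i}$ be the Hecke operator attached to $\mathrm{diag}(\varpi^{-1},\dots,\varpi^{-1},1,\dots,1)$, with $i$ entries $\varpi^{-1}$. Put
$$Q_v(X)=\sum_{i=0}^r(-1)^iq_v^{i(i-1)/2}\,T_{v,i}\,X^{r-i}.$$
On an unramified representation with Satake parameters $z_1,\dots,z_r$ this polynomial becomes $\prod_j(X-q_v^{(r-1)/2}z_j^{-1})$. We recall the proof of the Eichler–Shimura relation in order to fix normalisations.

**Lemma 2.2.1.** *For almost all $v$, the representation $H^*_c(M_K\otimes\bar F)$ is unramified at $v$ and is killed by $Q_v(\Phi_v)$.*

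*Proof.* Under Poincaré duality, the transposes of $T_{v,i}$ and $\Phi_v$ are $T_{v,r-i}T_{v,r}^{-1}$ and $q_v^{r-1}\Phi_v^{-1}$. These substitutions multiply $Q_v(\Phi_v)$ by an invertible operator. So we may work with ordinary cohomology. For almost all $v$ this is the cohomology of the smooth special fibre, by generic base change.

Drinfeld level structures at $v$ extend the $T_{v,i}$, up to integer factors, to finite flat correspondences on the integral model [Dr]. On the special fibre, a finite correspondence acts on cohomology through its underlying cycle. This cycle is determined by the zero-cycles that it assigns to the generic geometric points. These points are ordinary.

Lift an ordinary module $\phi$ to generic characteristic. The $v$-torsion of the lift contains a distinguished line, the kernel of reduction. Consider its subspaces of dimension $i$.

- Those containing the line specialise to the sums of the kernel of Frobenius and an étale submodule of rank $i-1$. Each sum occurs once.
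- The others specialise to the étale submodules of rank $i$. Each occurs $q_v^i$ times.

Let $U_i(\phi)$ be the sum of the quotients of $\phi$ by the étale submodules of rank $i$ of its $v$-torsion, with $U_{-1}=U_r=0$. We obtain $T_{v,i}=\mathrm{Fr}\,U_{i-1}+q_v^iU_i$. As $\mathrm{Fr}$ commutes with the $U_i$, the sum $Q_v(\mathrm{Fr})$ telescopes to zero. ∎

## 3. Automorphic recollections

### 3.1. Galois representations

We use the following results of L. Lafforgue [Lf]. The local components of a unitary cuspidal automorphic representation $\rho$ of $GL_n(\mathbb A)$ are tempered. Suppose that $\rho_\infty$ is the Steinberg representation, so that $\rho$ has a central character of finite order. Then there is an irreducible $\ell$-adic representation $\sigma(\rho)$ of dimension $n$ with these properties.

- At an unramified place $v$ with Satake parameters $z_j$, the eigenvalues of $\Phi_v$ are the $q_v^{(n-1)/2}z_j^{-1}$. Thus $\sigma(\rho)$ is pure of weight $n-1$, and the $z_j$ are $\ell$-adic units.
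- Inertia at $\infty$ acts unipotently, with a single Jordan block. The eigenvalues of $\Phi_\infty$ are $1,q_\infty,\dots,q_\infty^{n-1}$.

The restriction of $\sigma(\rho)$ to an open subgroup is semisimple and indecomposable, hence irreducible.

### 3.2. Eisenstein series

Fix $K$, and put $K'=\mathrm{Iw}\times K$ and $\mathcal C=C_c(G(F)\backslash G(\mathbb A)/K')$. For a standard parabolic $P=MN$, let $\mathcal C_P$ be the space of compactly supported functions on $N(\mathbb A)M(F)\backslash G(\mathbb A)/K'$ that are cuspidal along $M$. Write $i_P$ for normalised induction.

We use [MW2, II.1, IV.1]. The cuspidal representations $\rho$ of $M(\mathbb A)$ with $i_P(\rho)^{K'}\ne0$ form finitely many orbits under unramified twisting, and each orbit is a complex torus. By multiplicity one, the Fourier transform identifies $\mathcal C_P$ with the algebraic sections of the vector bundle with fibres $i_P(\rho)^{K'}$.

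There are two Hecke-equivariant maps. The first is the pseudo-Eisenstein map $\theta:\bigoplus_P\mathcal C_P\to\mathcal C$. The second, $\mathcal E$, pairs a function in $\mathcal C$ with the Eisenstein series induced from the $\rho^\vee$. It takes values in the rational sections of the same bundles. The formula for the constant terms gives
$$(\mathcal E\theta\varphi)(\rho)=\sum_wM(w)\,\varphi(w^{-1}\rho).\tag{3.2.1}$$
Here $w$ runs over the permutations of the blocks. The intertwining operators $M(w)$ are rational and satisfy $M(ww')=M(w)M(w')$.

**Lemma 3.2.2.** *The map $\theta$ is surjective and the map $\mathcal E$ is injective.*

*Proof.* Let $f$ be any nonzero function on $G(F)\backslash G(\mathbb A)/K'$. Choose $P$ minimal such that the constant term $f_P$ is nonzero. Then $f_P$ is cuspidal along $M$, so its support is compact modulo the centre of $M$ [H1].

Restrict $\bar f_P$ to a set on which the determinants of the blocks have fixed degrees, chosen so that the restriction is nonzero. This gives $\varphi\in\mathcal C_P$ with $\int f\cdot\theta\varphi\ne0$. The functions $f$ form the full dual of $\mathcal C$, so $\theta$ is surjective. Each $\theta\varphi$ is an integral of convergent Eisenstein series, so $\mathcal E$ is injective. ∎

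We need two facts about poles [MW1].

**(P1)** Let $\rho,\rho'$ be unitary cuspidal representations of general linear groups, and let $s_0\geq1$ be real. The operator $\rho|\det|^s\times\rho'\to\rho'\times\rho|\det|^s$ is holomorphic at $s_0$, unless $s_0=1$ and $\rho\simeq\rho'$. In that case the pole is simple.

**(P2)** Let $\chi$ be an idele class character. On $GL_m$, consider the operator that reverses the order of the factors of
$$\chi|\cdot|^{\frac{m-1}2+y_m}\times\dots\times\chi|\cdot|^{\frac{1-m}2+y_1}.$$
Its product with $\prod_i(y_{i+1}-y_i)$ is holomorphic at $y=0$. The value of this product at $y=0$ has as image the line $\chi\circ\det$.

# Part II. Statements

## 4. The theorems

**4.1.** — Let $\pi=(\pi_1,\dots,\pi_t)$ be a Steinberg datum. Put $m_j=n_1+\dots+n_{j-1}$ and
$$\delta(\pi)=\Delta\smallsetminus\{m_2,\dots,m_t\},\qquad J(\pi)=\{m_{j+1}: n_j=n_{j+1}=1,\ \pi_j=\pi_{j+1}\}.$$
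Thus $I(\pi)$ is induced from $P_{\delta(\pi)}(\mathbb A_f)$.

For $S\subset J(\pi)$, each new block of $P_{\delta(\pi)\cup S}$ is a union of blocks of size one carrying the same character $\chi$. Put $\chi\circ\det$ on it, keep the other $\pi_j$, and induce to $G_f$ without normalisation. This gives a subrepresentation $I^S(\pi)\subset I(\pi)$. It consists of the functions that are left invariant under the root subgroups $SL_2(\mathbb A_f)$ indexed by $S$, so $I^S=\bigcap_{i\in S}I^{\{i\}}$. We set
$$\Pi^S(\pi)=I^S(\pi)\Big/\sum_{i\in J(\pi)\smallsetminus S}I^{S\cup\{i\}}(\pi).$$
The representation $\Pi_k(\pi)$ of the introduction is $\Pi^{[k]}(\pi)$. For a given $K$, only finitely many $\pi$ have $I(\pi)^K\neq0$ [H1].

**Theorem 4.2.** *For $\varepsilon\subset\Delta$ and $h\geq0$ there is an isomorphism of representations of $G_f$*
$$H_h\bigl(G(F),\,v_\varepsilon^\vee\otimes C_c^\infty(G_f)\bigr)\simeq\bigoplus_\pi\Pi^{\varepsilon\smallsetminus\delta(\pi)}(\pi),$$
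*where $\pi$ runs over the Steinberg data with $\varepsilon\subset\delta(\pi)\cup J(\pi)$ and $|\varepsilon\cap\delta(\pi)|=h$.*

The $K$-invariants of the left side are the sum of the groups $H_h(\Gamma_g,v_\varepsilon^\vee)$, where $\Gamma_g=G(F)\cap gKg^{-1}$ and $g$ runs over $G(F)\backslash G_f/K$.

**Theorem 4.3.** *For $0\leq k\leq r-1$ there is an isomorphism of representations of $G_f\times\mathrm{Gal}(\bar F/F)$*
$$H_c^{r-1+k}\simeq\bigoplus_{\pi:\ [k]\subset J(\pi)}\Pi^{[k]}(\pi)\otimes\sigma(\pi_1)(-k).$$
*The other $H^i_c$ vanish.*

**4.4. Outline of the proof.** — Section 5 describes the module $\mathcal C\otimes_ZR$, and Section 6 deduces Theorem 4.2. Section 7 inserts the result into the spectral sequence of the uniformisation. This needs a finiteness argument, because the quotient (2.1.1) is not compact. Section 8 determines the Galois action.

# Part III. Proof of the theorems

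## 5. The completed space of automorphic functions

### 5.1. Decomposition according to Steinberg data

The ring $Z$ acts on $\mathcal C_P$ through a finite morphism from the tori of 3.2 to $\mathrm{Spec}\,Z$. So $\mathcal C_P\otimes_ZR$ is the sum of the completions of $\mathcal C_P$ at the points $\rho=\bigotimes\rho_j$ above $\mathfrak m$.

At such a point the supercuspidal support of $\rho_\infty$ is $\{|\cdot|^{a_1},\dots,|\cdot|^{a_r}\}$. Each $\rho_{j,\infty}$ is essentially tempered, so it is induced from Steinberg representations whose segments have the same centre. Two such segments would overlap, so there is only one. Therefore $\rho$ is a reordering of
$$\bigl(\pi_1|\det|^{c_1},\dots,\pi_t|\det|^{c_t}\bigr),\qquad c_j=m_j+\tfrac{n_j-r}2,$$
for a unique Steinberg datum $\pi$. The $c_j$ increase strictly, so the reordering is unique too.

Fix $\pi$, and write $\delta=\delta(\pi)$ and $J=J(\pi)$. For an ordering $w$ of the blocks, let $\hat I_w$ be the corresponding completion. It is a free $R_\delta$-module, and we regard it as an $\mathcal A$-module by Lemma 1.2.1.

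Let $\hat I$ be the completion for the increasing order. In this order, normalised induction of the $\pi_j|\det|^{c_j}$ is unnormalised induction of the $\pi_j$. Restricting functions to $G(\hat A)$ therefore gives
$$\hat I=\hat I_\infty\otimes V,\qquad V=I(\pi)^K.$$
The Hecke algebra of $K$ acts $R_\delta$-linearly on $R_\delta\otimes V$, and at the closed point this is its action on $I(\pi)^K$.

Put $V^S=I^S(\pi)^K$. Along the divisor $x_i=0$, for $i\in J$, the subrepresentation induced from a character of $GL_2(\mathbb A)$ is $\hat I^{(i)}_\infty\otimes V^{\{i\}}$.

Let $M_w:\hat I_w\to\hat I\otimes\mathrm{Frac}(R_\delta)$ be the intertwining operator, and put
$$L(\pi)=\sum_wM_w\hat I_w.$$

**Proposition 5.1.1.** *There is a Hecke-equivariant isomorphism $\mathcal C\otimes_ZR\simeq\bigoplus_\pi L(\pi)$.*

*Proof.* By Lemma 3.2.2, $\mathcal C$ is isomorphic to the image of $\mathcal E\theta$. This remains true after the flat base change $Z\to R$. The operator (3.2.1) then decomposes according to $\pi$. By the functional equations, it sends a family $(\varphi_w)_w$ to the family $\bigl(M_{w'}^{-1}\sum_wM_w\varphi_w\bigr)_{w'}$. So its image projects isomorphically onto $L(\pi)$. ∎

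### 5.2. An adapted basis

**Lemma 5.2.1.** *The space $V$ has a basis $\mathcal B$ such that each $V^{\{i\}}$, $i\in J$, is spanned by a subset of $\mathcal B$.*

*Proof.* It suffices to show that the $V^{\{i\}}$ generate a distributive lattice of subspaces. Let $M'$ be the Levi factor of $P_{\delta\cup J}$, and put
$$Y=C^\infty\bigl((P_\delta\cap M')(\mathbb A_f)\backslash M'(\mathbb A_f)\bigr).$$
Let $Y^{(i)}\subset Y$ be the subspace of functions invariant under $P_{\delta\cup\{i\}}\cap M'$. The space $V$ and its subspaces $V^{\{i\}}$ are obtained from $Y$ and the $Y^{(i)}$ by tensoring with a fixed representation of $M'(\mathbb A_f)$, inducing, and taking $K$-invariants. These functors are exact, so it suffices to treat $Y$.

For a finite set $\Sigma$ of places, let $Y_\Sigma\subset Y$ be the space of functions that depend only on the components in $\Sigma$. By 1.1 it is a multiplicity-free representation of finite length of $\prod_{v\in\Sigma}M'(F_v)$. Its lattice of subrepresentations is therefore distributive. The space $Y$ is the directed union of the $Y_\Sigma$, and the lemma follows. ∎

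For $b\in\mathcal B$, put $S(b)=\{i\in J:b\in V^{\{i\}}\}$. The vectors $b$ with $S(b)\supset S$ form a basis of $V^S$. Those with $S(b)=S$ give a basis of $\Pi^S(\pi)^K$.

### 5.3. Description by residues

Let $\tilde L$ be the set of $\varphi\in x_J^{-1}\hat I$ such that
$$(x_J\varphi\bmod x_i)\in\hat I^{(i)}_\infty\otimes V^{\{i\}}\qquad\text{for all }i\in J.$$
It is stable under $\mathcal A$ and under the Hecke algebra of $K$. By Lemma 1.2.3, the condition says that the component of $\varphi$ indexed by $(\varepsilon,b)$ may have a pole along $x_i=0$ only if $i\in\varepsilon\cap S(b)$. Hence, as an $\mathcal A$-module,
$$\tilde L=\bigoplus_{b\in\mathcal B}L_{S(b)}\otimes b.\tag{5.3.1}$$

For $S\subset J$ we have $e_S\hat I=R_\delta\otimes V$. Consider the leading coefficient
$$\lambda_S:e_S\tilde L\to V,\qquad\varphi\mapsto(x_S\varphi)(0).$$
This map is Hecke-equivariant. By (5.3.1) its image is $V^S$. Moreover, the composite $e_S\tilde L\to V^S\to\Pi^S(\pi)^K$ picks out the summands with $S(b)=S$ and reduces them modulo the radical of $\mathcal A$. So the maps $\lambda_S$ induce a Hecke-equivariant isomorphism
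$$\tilde L/\mathrm{rad}(\mathcal A)\tilde L\simeq\bigoplus_{S\subset J}v_S\otimes\Pi^S(\pi)^K.\tag{5.3.2}$$

**Proposition 5.3.3.** *We have $L(\pi)=\tilde L$.*

*Proof.* We first show that $M_w\hat I_w\subset\tilde L$. The operator $M_w$ is a product of operators of rank one, with one factor for each pair $j<j'$ that $w$ puts in decreasing order. This factor is evaluated near
$$s=c_{j'}-c_j\ \geq\ \frac{n_j+n_{j'}}2\ \geq\ 1.$$
We have $s=1$ only if $j'=j+1$ and $n_j=n_{j'}=1$. By (P1), the factor is holomorphic unless $j'=j+1$ and $i=m_{j+1}$ lies in $J$. In that case it has a simple pole along $x_i=0$. So $x_JM_w$ is holomorphic.

Suppose that the factor attached to $i\in J$ occurs in $M_w$. The blocks $j$ and $j+1$ are adjacent in the increasing order, so we can choose the factorisation in which this factor is applied last. The other factors have no pole along $x_i=0$. By (P2) with $m=2$, the reduction of $x_JM_w$ modulo $x_i$ takes values in $\hat I_\infty^{(i)}\otimes V^{\{i\}}$. If the factor does not occur, this reduction is zero. Thus $L(\pi)\subset\tilde L$.

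For the converse, Nakayama's lemma and (5.3.2) reduce us to showing that $\lambda_S(e_SL(\pi))=V^S$ for each $S\subset J$. Let $w$ reverse the order inside each string of characters joined by $S$, and fix the other blocks. By (P2) and the exactness of induction, $x_SM_w$ is holomorphic. Its value at the closed point maps onto the subrepresentation in which these strings are merged. By Lemma 1.2.3, the $e_S$-component of this subrepresentation is $V^S$. ∎

## 6. Proof of Theorem 4.2

For a compact open subgroup $U\subset G_\infty$, the projective representation $C_c(G_\infty/U)$ is acyclic for the discrete group $\Gamma_g$, since the stabilisers are finite. Its coinvariants are $C_c(\Gamma_g\backslash G_\infty/U)$.

Resolve $v_\varepsilon^\vee$ by sums of such representations. We find that $H_h(G(F),v_\varepsilon^\vee\otimes C_c(G_f/K))$ is the $h$-th Tor group, over the Hecke algebra of $G_\infty$, of $C_c^\infty(G(F)\backslash G(\mathbb A))^K$ and $v_\varepsilon^\vee$. Its linear dual is
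$$\mathrm{Ext}^h_{\mathcal H}(\mathcal C,v_\varepsilon^{\rm Iw})=\mathrm{Ext}^h_{\mathcal H\otimes R}(\mathcal C\otimes_ZR,v_\varepsilon^{\rm Iw})=\bigoplus_\pi\mathrm{Ext}^h_{\mathcal A}(L(\pi),v_\varepsilon).$$

By Proposition 5.3.3 and (5.3.1), Lemma 1.2.2 applies to $L(\pi)$. So the summand indexed by $\pi$ vanishes unless $h=|\varepsilon\cap\delta(\pi)|$. In that case it equals $\mathrm{Hom}_{\mathcal A}(L(\pi),v_S)$ with $S=\varepsilon\smallsetminus\delta(\pi)$. By (5.3.2), this is the dual of $\Pi^S(\pi)^K$ if $S\subset J(\pi)$, and is zero otherwise.

The isomorphisms come from $\mathcal E$ and the maps $\lambda_S$. They do not depend on $\mathcal B$, and they are compatible with change of $K$ and with the action of $G_f$. ∎

## 7. The spectral sequence of the uniformisation

Fix $K$ and a place $u\neq\infty$ at which $K$ is maximal. Let $\mathbb T=\mathbb Z_\ell[T_{u,1},\dots,T_{u,r-1},T_{u,r}^{\pm1}]$ be the spherical Hecke algebra at $u$.

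**Lemma 7.1.** *For every open subgroup $U$ of $G(\mathcal O_\infty)$, the module $\mathbb Z_\ell[G(F)\backslash G(\mathbb A)/(U\times K)]$ is finitely generated over $\mathbb T$.*

*Proof.* The double cosets are the classes $[E]$ of vector bundles of rank $r$ on the curve, with a level structure away from $u$. Let $d=\deg u$. Let $p_E$ be the concave Harder–Narasimhan polygon of $E$, and put
$$\nu(E)=\sum_{i=1}^{r-1}\Bigl(p_E(i)-\frac ir\deg E\Bigr)\in\frac1{r!}\mathbb Z_{\geq0}.$$
Up to twisting by powers of $\mathcal O(u)$, there are finitely many $[E]$ whose consecutive slopes all differ by at most $d$. We show by induction on $\nu$ that they generate the module.

Suppose that the slope drops by more than $d$ after the step $E_j\subset E$ of rank $j$. Let $E'\subset E$ be the kernel of the map $E\to E_j|_u$ given by a retraction of $E_j|_u\subset E|_u$. Then $E'$ is an extension of $E/E_j$ by $E_j(-u)$. So
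$$p_{E'}(i)=p_E(i)-d\min(i,j),$$
this polygon has a vertex at $j$, and $\nu(E')<\nu(E)$.

A Hecke operator at $u$ sends $[E']$ to the sum of the $[E'']$ with $E''\supset E'$ and $E''/E'\simeq k(u)^j$. One of these is $E$. Passing from $E'$ to $E''$ raises the degree of a subbundle of rank $i$ by at most $d\min(i,j)$, so $p_{E''}\le p_E$.

If $p_{E''}=p_E$, the step of rank $j$ in $E''$ meets $E'$ in a subbundle of maximal degree, which must be $E_j(-u)$. That step is then $E_j$, and $E''=E$. So all the other $E''$ have $\nu(E'')<\nu(E)$, and the induction applies. ∎

**Lemma 7.2.** *Let $N_h=H_h\bigl(G(F),v_\varepsilon(\mathbb Z_\ell)\otimes\mathbb Z_\ell[G_f/K]\bigr)$. The torsion of $N_h$ has bounded exponent, and the quotient of $N_h$ by its torsion is finitely generated over $\mathbb Z_\ell$.*

*Proof.* Finitely generated smooth $\mathbb Z_\ell[G_\infty]$-modules are noetherian [DHKM]. So $v_\varepsilon(\mathbb Z_\ell)$ has a resolution by finite sums of modules $\mathbb Z_\ell[G_\infty/U]$, with $U$ an open pro-$p$ subgroup of $G(\mathcal O_\infty)$. The stabilisers in $G(F)$ of the points of $G(\mathbb A)/(U\times K)$ are finite $p$-groups. Hence $N_h$ is the homology of a complex of finite sums of the modules of Lemma 7.1. It is therefore finitely generated over the noetherian ring $\mathbb T$, and its torsion has bounded exponent.

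By Theorem 4.2, $N_h\otimes\mathbb Q_\ell$ is finite-dimensional. By 3.1, the eigenvalues of $\mathbb T$ on it are $\ell$-adic integers. So $\mathbb T$ acts on it through a finite $\mathbb Z_\ell$-algebra, which gives the second assertion. ∎

The Galois representation
$$\sigma(\pi)=\bigoplus_j\sigma(\pi_j)(-m_j)$$
has summands of strictly increasing weights $w_j=2m_j+n_j-1$. So it determines the sequence $\pi$. For almost all $v$, the polynomial $Q_v$ acts on $I(\pi)^K$ as the characteristic polynomial of $\Phi_v$ on $\sigma(\pi)$. Distinct Steinberg data therefore have distinct systems of Hecke eigenvalues, even after finitely many places are discarded. Let $H^i_c[\pi]\subset H^i_c$ be the generalised eigenspace belonging to $\pi$.

**Proposition 7.3.** *We have $H^i_c=\bigoplus_\pi H^i_c[\pi]$. The summands that can be nonzero are the following.*

1. *If $n_1=1$ and $[k]\subset J(\pi)$, then $H_c^{r-1+k}[\pi]\simeq\Pi^{[k]}(\pi)$, and $\Phi_\infty$ acts on it by $q_\infty^k$.*
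2. *If $n_1\geq2$, then $H_c^{r-1}[\pi]$ is a direct sum of $n_1$ copies of $\Pi^\emptyset(\pi)$, on which $\Phi_\infty$ acts by $1,q_\infty,\dots,q_\infty^{n_1-1}$ respectively.*

*Proof.* Let $\Lambda=\mathbb Z/\ell^n$. The direct image with compact support of $\Lambda$ along the torsor (2.1.1) has stalks $\Lambda[G(F)]$, so its derived coinvariants are $\Lambda$. By (2.1.2) and the comparison theorem [B, §7.1], we get a spectral sequence
$$H_h\bigl(G(F),v_{[k]^*}(\Lambda)\otimes\Lambda[G_f/K]\bigr)(-k)\ \Longrightarrow\ H_c^{r-1+k-h}(M_K\otimes\bar F,\Lambda).$$
It is compatible with change of $n$ and $K$, with $G_f$, and with the decomposition group at $\infty$. In the notation of Lemma 7.2, with $\varepsilon=[k]^*$, the term on the left is an extension of $N_{h-1}[\ell^n]$ by $N_h/\ell^n$.

Consider the inverse systems that have a finite filtration in which each graded piece either consists of finite groups or is killed by a fixed power of $\ell$. This class is stable under subquotients. On it, $\varprojlim^1$ has bounded exponent, so the functor $(\varprojlim)\otimes\bar{\mathbb Q}_\ell$ is exact. By Lemma 7.2 our terms belong to this class. Passing to the limit over $n$, and then over $K$, gives
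$$H_h\bigl(G(F),v_{[k]}^\vee\otimes C_c^\infty(G_f)\bigr)(-k)\ \Longrightarrow\ H_c^{r-1+k-h}.$$
On the terms indexed by $k$, the element $\Phi_\infty$ acts by $q_\infty^k$. So the spectral sequence degenerates, and the eigenspaces of $\Phi_\infty$ split the filtration of the abutment.

Now apply Theorem 4.2 with $\varepsilon=[k]$. A datum $\pi$ contributes only if $[k]\subset\delta(\pi)\cup J(\pi)$.

- Suppose $n_1\geq2$. Then $n_1\notin\delta(\pi)\cup J(\pi)$, so the condition is $k\leq n_1-1$. The contribution is $\Pi^\emptyset(\pi)$, with $h=k$.
- Suppose $n_1=1$. Then $1\notin\delta(\pi)$, and $i\in J(\pi)$ implies $i+1\notin\delta(\pi)$. So the condition is $[k]\subset J(\pi)$. The contribution is $\Pi^{[k]}(\pi)$, with $h=0$. ∎

## 8. The Galois action: proof of Theorem 4.3

### 8.1. Weights

The Galois representation $H^i_c[\pi]^K$ is mixed [De, 3.3.1], so its irreducible constituents are pure. By Lemma 2.2.1 and Proposition 7.3, for almost all $v$ the operator $\Phi_v$ on it is killed by the characteristic polynomial of $\Phi_v$ on $\sigma(\pi)$. So the weight of each constituent is one of the $w_j$.

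The determinant of a constituent is the product of a character of finite order and a character of the Galois group of the constant field [De, 1.3.4]. Its weight can thus be read at any place. Therefore the weight of a constituent is the mean of the weights of the eigenvalues of $\Phi_\infty$ on it.

In case (1) of Proposition 7.3 this mean is $2k=w_{k+1}$. In case (2) it is at most $2n_1-2$, whereas $w_j\geq2n_1$ for $j\geq2$, so it equals $w_1$.

The factors of the characteristic polynomial that come from the other weights act invertibly. In case (1), it follows that $\Phi_v$ acts by the same scalar as on $\sigma(\pi_{k+1})(-k)=\sigma(\pi_1)(-k)$. Chebotarev's theorem then proves Theorem 4.3 for the data with $n_1=1$.

In case (2), we obtain in the same way that every element $g$ of the Galois group, acting on $H_c^{r-1}[\pi]$, is killed by the characteristic polynomial of $\sigma(\pi_1)(g)$.

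### 8.2. The case $n_1\geq2$

Put $n=n_1$, $\sigma=\sigma(\pi_1)$ and $\Pi=\Pi^\emptyset(\pi)$.

**Lemma 8.2.1.** *Every $G_f$-endomorphism of $\Pi$ is a scalar.*

*Proof.* The local component $I(\pi)_v$ is induced from tempered representations with increasing exponents, so it is the contragredient of a standard module. By [JS] it has a unique irreducible quotient. This quotient is generic and occurs with multiplicity one.

Let $\Sigma$ be a large finite set of places, and take the invariants in $\Pi$ of the maximal compact subgroup outside $\Sigma$. They form a quotient of $\bigotimes_{v\in\Sigma}I(\pi)_v$. If nonzero, this quotient has a unique irreducible quotient, of multiplicity one, so its endomorphisms are scalars. These spaces of invariants increase with $\Sigma$ and exhaust $\Pi$. ∎

By Proposition 7.3 and this lemma, $H_c^{r-1}[\pi]=\Pi\otimes\tau$ for a Galois representation $\tau$ of dimension $n$. The next lemma completes the proof of Theorem 4.3.

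**Lemma 8.2.2.** *We have $\tau\simeq\sigma$.*

*Proof.* Let $\mathbf H$ be the Zariski closure of the image of $\tau\oplus\sigma$. By 8.1, for every $g\in\mathbf H$ each eigenvalue of $\tau(g)$ is an eigenvalue of $\sigma(g)$.

Some power of $\Phi_\infty$ lies in the identity component $\mathbf H^\circ$ and has $n$ distinct eigenvalues on $\tau$. So $\tau$ and $\sigma$ have the same characteristic polynomial on a nonempty open subset of $\mathbf H^\circ$, and hence on all of $\mathbf H^\circ$. By 3.1, the restriction of $\sigma$ to $\mathbf H^\circ$ is irreducible. Hence the two restrictions are isomorphic, and $\tau\simeq\sigma\otimes\xi$ for a character $\xi$ of $\mathbf H/\mathbf H^\circ$.

Inertia at $\infty$ provides a unipotent element of $\sigma(\mathbf H^\circ)$ with a single Jordan block. It fixes a unique complete flag. This is then the only complete flag fixed by a Borel subgroup $B\subset\sigma(\mathbf H^\circ)$ containing that element. The flag is also fixed by $\sigma(\Phi_\infty)$.

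By the conjugacy of Borel subgroups, each component of $\mathbf H$ contains an element $g$ such that $\sigma(g)$ normalises $B$, and hence fixes the flag. Take $m$ large with $\Phi_\infty^m\in\mathbf H^\circ$. The eigenvalues of the triangular matrix $\sigma(g\Phi_\infty^m)$ then have pairwise distinct complex absolute values. Multiplication by the root of unity $\xi(g)$ sends each of them to one of them. So $\xi(g)=1$. ∎

# Part IV. Complements

## 9. Consequences

**Corollary 9.1.** *Let $H^i=H^i(M_K\otimes\bar F,\bar{\mathbb Q}_\ell)$.*

1. *The Galois action on $H^i$ and on $H^i_c$ is semisimple. In particular the weight filtration splits.*
2. *For $i<r-1$, an open subgroup of the Galois group acts trivially on $H^i(i)$.*
3. *For $i\neq i'$, the Galois representations $H^i_c$ and $H_c^{i'}$ have no common constituent. So nothing cancels in $\sum(-1)^iH^i_c$.*
4. *For $j>0$, no nonzero vector of $H^{2j}(j)$ is fixed by an open subgroup. So every algebraic cycle of positive codimension on $M_K\otimes\bar F$ has class zero.*

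*Proof.* Parts (1) and (2) follow from Theorem 4.3 and Poincaré duality.

For $k\geq1$, the constituents of $H_c^{r-1+k}$ are characters of weight $2k$. The only characters in $H_c^{r-1}$ have weight $0$. This gives (3).

The characters in $H^{2j}$ have weight $4j$. The other constituents have dimension at least two and remain irreducible on open subgroups. This gives (4). ∎

**Corollary 9.2.** *The Betti numbers of $M_K$ are independent of $\ell$. They are given by*
$$\dim H^{r-1-k}=\sum_{\pi:\ [k]\subset J(\pi)}n_1\sum_{[k]\subset S\subset J(\pi)}(-1)^{|S|-k}\dim I^S(\pi)^K.$$

*Proof.* Apply inclusion–exclusion to the basis of Lemma 5.2.1, and use Theorem 4.3. ∎

## 10. Comparison with known cases

**10.1.** — For $r=2$, Theorem 4.3 says that $H^1_c$ is the sum of the cuspidal part found in [Dr] and of the space of functions on the cusps, modulo those that are constant on each component.

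**10.2.** — Take $\varepsilon=\Delta$ in Theorem 4.2. Only two kinds of data contribute: a single cuspidal representation, in degree $r-1$, and $r$ equal characters, in degree $0$. This is Harder's theorem [H2] for these groups.

**10.3.** — Take $A=\mathbb F_q[T]$ and let $K$ be the principal congruence subgroup of level $T$. The only datum with $I(\pi)^K\neq0$ is $(1,\dots,1)$. Theorem 4.3 gives, in degree $r-1+k$, the generalised Steinberg representation of $GL_r(\mathbb F_q)$ attached to $P_{[k]}$, twisted by $(-k)$. This is the cohomology of the complement of the $\mathbb F_q$-rational hyperplanes in $\mathbb P^{r-1}$, which is what $M_K$ is in this case.
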